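# Deterministic Dynamic Spanners: Optimal Stretch in $\tilde O(\sqrt n)$ Time and Constant Stretch in Constant Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhattacharya, Saranurak, and Sukprasert [ESA'22] gave a deterministic fully dynamic $3$-spanner with $\tilde O(\sqrt n)$ worst-case update time and asked whether it extends to every stretch $2k-1$. We show that it does. For every $k$, we deterministically maintain a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges in $\tilde O(\sqrt n)$ worst-case update time. The previous deterministic bounds for this trade-off were $O(n)$ amortized for $k=3$ and $\mathrm{poly}(n)$ for $k\ge4$.

We also show that a larger constant stretch removes the dependence on $n$ entirely. For every fixed $\epsilon>0$, we deterministically maintain a $2^{O(1/\epsilon^2)}$-spanner with $O(n^{1+\epsilon})$ edges in $O(1)$ worst-case update time. This improves on the polynomial update time of Chuzhoy and Parter [SODA'25].

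## 1 Introduction

When a dynamic algorithm serves as a subroutine, its next update usually depends on its previous output. It must then work against an *adaptive* adversary. Many fast randomized algorithms are analyzed only against an *oblivious* one, who fixes the updates in advance. Deterministic algorithms need no such assumption.

The two settings are far apart for the *fully dynamic spanner* problem. An $\alpha$-spanner of an unweighted undirected $n$-vertex graph $G=(V,E)$ is a subgraph $H$ with $\mathrm{dist}_H(u,v)\le\alpha\cdot\mathrm{dist}_G(u,v)$ for all $u,v$. The task is to maintain a sparse spanner under edge insertions and deletions. Stretch $2k-1$ with $O(n^{1+1/k})$ edges is the best possible trade-off under Erdős' girth conjecture. Against an oblivious adversary, it can be achieved up to logarithmic factors in polylogarithmic amortized time [BKS12, FG19], and in polylogarithmic worst-case time for constant $k$ [BFH19].

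Deterministic algorithms are much slower. Ausiello, Franciosa, and Italiano [AFI06] handle $k\le3$ in $O(n)$ amortized time. Bhattacharya, Saranurak, and Sukprasert [BSS22] handle every $k$ with $O(\log n)$ amortized recourse, but in $\mathrm{poly}(n)$ time. For $k=2$ they obtain $\tilde O(\sqrt n)$ worst-case time, and they leave its extension to larger $k$ open. Chuzhoy and Parter [CP25] reach update time $n^{O(\delta)}$, with a stretch exponential in $1/\delta^6$. This leaves two questions.

> *Can the optimal trade-off be maintained deterministically in sublinear time for every $k$? How fast can a sparse spanner be maintained if any constant stretch is acceptable?*

Our main result answers the first question and resolves the open problem of [BSS22]. Throughout, the graph is initially empty, and $\tilde O(\cdot)$ hides a $\mathrm{polylog}(n)$ factor.

**Theorem 1.** *There is a deterministic algorithm that, given $k\ge1$ and an $n$-vertex graph under edge insertions and deletions, maintains a $(2k-1)$-spanner with $\tilde O(n^{1+1/k})$ edges in $\tilde O(\sqrt n)$ worst-case update time.*

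We store a short detour for each edge and make sure that no edge lies on more than $\tilde O(\sqrt n)$ detours. Bounding the congestion of stored detours is also the strategy of [CKL+22, KMZ24], where the stretch is $n^{o(1)}$. To get stretch exactly $2k-1$, we start from the clustering of Baswana and Sen [BS07], in the variant that stops halfway and joins pairs of clusters. We derandomize it so that the branches of all clusters carry balanced loads. On dense graphs, clusters built from trees are too congested, and we replace tree edges by bundles of interchangeable two-edge paths.

Our second result answers the other question.

**Theorem 2.** *For every fixed $\epsilon>0$, there is a deterministic algorithm that, after $\tilde O(n)$ preprocessing, maintains a $2^{O(1/\epsilon^2)}$-spanner with $O(n^{1+\epsilon})$ edges under edge insertions and deletions in $O(1)$ worst-case update time.*

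The model is the word RAM, and the hidden constants and logarithmic exponents depend on $\epsilon$. In particular, the worst-case recourse is constant.

The algorithm repeatedly glues together walks whose endpoints agree on one more digit. This is a graph version of the pairing in [BKW03, Wag02], and its first step is the bucketing of [GP17, BSS22]. The resulting walks form a routing table in the spirit of [PRR97].

| Ref. | Stretch | Size | Update time | Type |
|---|---|---|---|---|
| [BKS12, FG19] | $2k-1$ | $\tilde O(n^{1+1/k})$ | $O(k\log^2n)$ amortized | rand. oblivious |
| [BFH19] | $2k-1$ | $\tilde O(n^{1+1/k})$ | $O(1)^k\log^3n$ worst-case | rand. oblivious |
| [BBG+22] | $\mathrm{polylog}(n)$ | $\tilde O(n)$ | $\mathrm{polylog}(n)$ amortized | rand. adaptive |
| [AFI06] | $2k-1$, $k\le3$ | $O(n^{1+1/k})$ | $O(n)$ amortized | deterministic |
| [BSS22] | $3$ | $O(n^{3/2})$ | $\tilde O(\sqrt n)$ worst-case | deterministic |
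| [BSS22] | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\mathrm{poly}(n)$ | deterministic |
| [CP25] | $\mathrm{poly}(k)2^{O(1/\delta^6)}$ | $n^{1+O(1/k)}$ | $n^{O(\delta)}$ worst-case, $\delta\ge1/k$ | deterministic |
| **Theorem 1** | $2k-1$ | $\tilde O(n^{1+1/k})$ | $\tilde O(\sqrt n)$ worst-case | deterministic |
| **Theorem 2** | $2^{O(1/\epsilon^2)}$ | $O(n^{1+\epsilon})$ | $O(1)$ worst-case | deterministic |

*Table 1: Fully dynamic spanner algorithms.*

**Organization.** Section 2 gives the abstraction behind both algorithms. Section 3 proves Theorem 1 from a static lemma, which Section 4 proves. Section 5 proves Theorem 2. Proofs of auxiliary tools are in the appendices.

## 2 Witness Systems: Abstraction

We borrow the words *job*, *routine*, and *load* from [BSS22].

**Witnesses, Routines, Jobs, and Loads.** A *witness* for an edge $uv$ is a walk from $u$ to $v$ in $G$, cut into consecutive subwalks called *routines*. It may repeat edges and may use $uv$ itself. The *trivial* witness is the edge alone. The *job* of a routine is the triple consisting of its first vertex, its last vertex, and its length.

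A *witness system* has one witness for every edge. Its *length* is the maximum length of a witness. Its *load* is the maximum number of witnesses that contain a common edge.

**Lemma 3.** *Given a witness system of length $\alpha$ with $J$ distinct jobs, pick one routine for each job. Their union $H$ is an $\alpha$-spanner with at most $\alpha J$ edges. When one witness is added, removed, or replaced, $H$ can be updated with $O(\alpha)$ dictionary operations.*

*Proof.* In the witness of $uv$, replace each routine by the one picked for its job. This gives a $u$–$v$ walk of the same length in $H$. To maintain $H$, keep a list of the routines of each job and pick the first one. For each edge, count the picked routines that use it. ∎

We write $\bar W$ for the reverse of a walk $W$, and $\circ$ for concatenation. We assume that $n$ exceeds a suitable constant, since otherwise we can take $H=G$.

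## 3 $(2k-1)$-Spanner with Near-optimal Size and Sublinear Update Time

Let $K=n^{1/k}$. We may assume $2\le k\le\lceil\log n\rceil$: the case $k=1$ is trivial, and larger $k$ improves the size bound only by a constant factor. The key lemma is static.

**Lemma 4.** *Given a simple graph with $m$ edges on $V$, one can deterministically compute in $\tilde O(m)$ time a witness system of length at most $2k-1$ with $\tilde O(nK)$ jobs and load at most $\lambda=\tilde O(\sqrt n)$.*

We dynamize it by rebuilding in the background, in the style of [OvL81].

**Resets.** Time is measured in updates. To *reset* an edge is to give it the trivial witness and *stamp* it with the current time. An inserted edge is reset. When an edge $f$ is deleted, we reset every edge whose witness contains $f$. Each update also advances through a cyclic list of all vertex pairs and resets the current pair if it is an edge. Hence no stamp is more than $n^2$ steps old.

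**Batches.** Let $\sigma$ range over the powers of two from $4$ up to the first one that is at least $n^2$. For every positive multiple $\tau$ of $\sigma$, a *batch* $(\tau,\sigma)$ handles the window $(\tau-\sigma,\tau]$. It runs during the $\sigma$ updates after time $\tau$, spreading the work of each phase evenly.

1. *Compute* (first $\sigma/4$ updates). Scan the log of resets in the window and collect the set $X$ of edges still stamped in it. Apply Lemma 4 to $X$, and call the resulting witnesses *proposed*.
2. *Catch up* (next $\sigma/4$ updates). Replay updates $\tau+1,\dots,\tau+\sigma/2$, two at a time. For each deletion of an edge $f$, reset all present edges whose proposed witness contains $f$.
3. *Install* (last $\sigma/2$ updates). Treat each new deletion immediately as in phase 2. Meanwhile, go through $X$ and give the proposed witness to each edge that is present and still stamped in the window. Its stamp does not change.

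*Proof of Theorem 1.* All edges of $X$ were present at time $\tau$. If an edge of a proposed witness has been deleted since then, the owner of that witness has been deleted or reset, so the witness is not installed. Thus we have a witness system after every update.

The window of $(\tau,\sigma)$ is half of the window of a batch $(\tau',2\sigma)$ with $\tau'\in\{\tau,\tau+\sigma\}$. That batch installs only after time $\tau+\sigma$ and finishes by time $\tau+3\sigma$. It replaces every remaining witness of $(\tau,\sigma)$. For the largest $\sigma$, the cyclic resets have the same effect. So at any time only $O(\log n)$ batches have proposed or installed witnesses.

It follows that an update causes at most $\mu=O(\lambda\log n)$ resets. A window of length $\sigma$ therefore contains at most $\mu\sigma$ resets, and its batch needs $\tilde O(\mu)$ time per update.

Each of the $O(\log n)$ batches contributes $\tilde O(nK)$ jobs. The edges whose witness comes from no batch were stamped in the last $8$ updates, so they add $O(\mu)$ jobs. Lemma 3, with balanced search trees as dictionaries, completes the proof. ∎

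## 4 Low-load Witnesses: Construction (Proof of Lemma 4)

Set $\delta=1/(100\log n)$, $L=\lceil\ln(4n^3)/\delta\rceil$, and $\rho=12L/\delta$. We use the following form of Raghavan's method of pessimistic estimators [Rag88], proved in Appendix A.

**Lemma 5 (Sampling).** *Let $X$ be a set of $n^{O(1)}$ items, let $p\in(0,1]$, and let at most $n^3$ nonnegative weight functions on $X$ be given. In time near-linear in $|X|$ and their total support, one can deterministically find $Y\subseteq X$ such that each given function $w$ satisfies*
$$|w(Y)-p\,w(X)|\le\delta p\,w(X)+L\max_x w(x).$$

**Corollary 6 (Partitioning).** *Given at most $n^3$ subsets of $X$ and a power of two $h\le n$, one can partition $X$ into $h$ parts in near-linear time, so that each part contains between $|A|/(2h)-2L$ and $2|A|/h+3L$ elements of each given subset $A$.*

**Preparation.** Let $d=\lceil m/n\rceil$. If $d<K\rho/\delta$, trivial witnesses suffice. Otherwise $m\ge n$, and it is enough to give witnesses to, or *settle*, a third of the edges within the bounds of Lemma 4. We then repeat on the graph of unsettled edges, losing a factor $O(\log n)$ in jobs and load.

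Split each vertex into *nodes* of degree at most $d$. This gives a simple graph with the same edges and at most $n+2m/d\le3n$ nodes. Mapping nodes back to vertices preserves lengths and loads, and can only merge jobs.

An edge is *live* until it is settled or set aside. To *peel* is to repeatedly set aside all live edges at a node that has fewer than $d/12$ of them. Each node triggers this at most once, so all peeling together sets aside at most $nd/4\le m/2$ edges.

We view an edge $uv$ as two arcs $(u,v)$ and $(v,u)$.

### 4.1 The Sparse Case: $d\le K\rho\sqrt n$

This case includes every graph when $k=2$. Let $a=\lfloor(k-1)/2\rfloor$ and $b=\lfloor k/2\rfloor$, so $a+b=k-1$. Define
$$P_0=1,\qquad P_i=\max\{n^{-1/2},\ \rho/(dK^{i-1})\}\quad(1\le i\le b).$$
Since $d\ge K\rho$ and $K^b\le\sqrt n$, we have $n^{-1/2}\le P_i\le K^{-i}$.

**Centers and Stems.** We build sets of *centers* $S_0\supseteq\dots\supseteq S_b$, where $S_0$ consists of all nodes. At level $i$, each live arc $(u,v)$ has a *stem* $T_i(u,v)$, which is a walk of length $i$ from $u$ to $S_i$. Level-$0$ stems have no edges. The *target* of an arc $(u,w)$ is the last node of $T_i(w,u)$.

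For $i=0,\dots,b-1$, let $p=P_{i+1}/P_i$ and $q=\min\{1,K\rho/(pd)\}$. In every round $pd\ge\rho$, and for $i\ge1$ also $p\ge1/K$. Hence
$$\rho\le pqd\le K\rho\qquad\text{and}\qquad pq\le\delta.\tag{1}$$
Round $i$ has four steps.

1. While some node $u$ has more than $pd/\rho$ live arcs with a common target $c$, settle their edges. The witness for such an arc $(u,w)$ is the routine $(u,w)\circ T_i(w,u)$, followed by the edges of $\bar T_i(w,u)$ as separate routines. Then peel.
2. Sample $S_{i+1}$ from $S_i$ at rate $p$ by Lemma 5. Use the all-ones function and, for each $u$, the function counting the live arcs of $u$ by target. A live arc with target in $S_{i+1}$ is a *candidate*.
3. Sample *ports* from the candidates at rate $q$. Use, for each $u$, the indicator of the candidates leaving $u$. If $i\ge1$, also use, for each arc $f$, the indicator of the candidates $(u,w)$ such that $T_i(w,u)$ ends with $f$.
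4. Distribute the live arcs of each node $u$ evenly among its ports. If $(u,v)$ is assigned to the port $(u,w)$, set $T_{i+1}(u,v)=(u,w)\circ T_i(w,u)$.

After the last round, we settle every live edge $uv$. Its witness consists of the edges of $T_a(u,v)$ as separate routines, then the single routine $\bar T_a(u,v)\circ(u,v)\circ T_b(v,u)$, and then the edges of $\bar T_b(v,u)$ as separate routines.

This witness has length $a+k+b=2k-1$, and those of step 1 are shorter. Every edge that is not peeled gets settled, and the running time is $\tilde O(m)$.

**Claim 7.** *In step 4, each node with live arcs has at least one and at most $O(K\rho)$ ports. Each port is assigned at most $(1+6\delta)/(pq)$ arcs.*

*Proof.* Let $u$ have live degree $z\in[d/12,d]$. After step 1, its weight function has maximum at most $pd/\rho$, and $Lpd/\rho=\delta pd/12\le\delta pz$. So $u$ has $(1\pm2\delta)pz$ candidates.

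By (1), $L\le\delta pqz$. So $u$ has at least $(1-4\delta)pqz$ and at most $O(K\rho)$ ports. A port receives at most $\lceil1/((1-4\delta)pq)\rceil$ arcs, which is at most $(1+6\delta)/(pq)$ because $pq\le\delta$. ∎

**Claim 8.** *There are $\tilde O(nK)$ jobs.*

*Proof.* Every edge of a stem is a port, and there are $\tilde O(nK)$ ports.

Step 1 never applies in round $0$, since the graph is simple and $pd/\rho\ge1$. In a later round it creates at most $\rho/p\le K\rho$ jobs $(u,c,i+1)$ for each node $u$.

Finally, $|S_{i+1}|\le(1+\delta)p|S_i|+L$ gives $|S_i|=\tilde O(n/K^i)$. So the routines of length $k$ built at the end have at most $|S_a||S_b|=\tilde O(n^2/K^{k-1})=\tilde O(nK)$ jobs. ∎

**Claim 9.** *The load is $\tilde O(\sqrt n)$.*

*Proof.* For $i\ge1$, let $\lambda_i$ be the maximum number of level-$i$ stems that end with the same arc. Because $d\le K\rho\sqrt n$, we have $P_1d/(K\rho)\le1$. So in every round,
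$$\frac{P_{i+1}}{pq}=\max\Big\{P_i,\ \frac{P_{i+1}d}{K\rho}\Big\}\le1.$$
Claim 7 now gives $P_1\lambda_1\le2$.

For $i\ge1$, step 3 selects at most $(1+\delta)q\lambda_i+L$ ports whose continuation ends with a given arc. Multiplying by the bound of Claim 7 gives
$$P_{i+1}\lambda_{i+1}\le(1+8\delta)P_i\lambda_i+2L.$$
Hence $\lambda_i=O(kL/P_i)=\tilde O(\sqrt n)$.

Two level-$i$ stems that use the same arc in the same position coincide from there on, so they end with the same arc. An edge therefore lies on at most $2i\lambda_i$ level-$i$ stems. Each stem is used only in the witness of its own edge, so the load is at most $1+\sum_i2i\lambda_i$. ∎

### 4.2 The Dense Case: $d>K\rho\sqrt n$

Here $k\ge3$. We obtain length $5$ with $\tilde O(n^{5/4})$ jobs if $k\in\{3,4\}$, and length $9$ with $\tilde O(n)$ jobs if $k\ge5$. Both satisfy Lemma 4.

Let $g$ be the power of two in $[n^{1/4},2n^{1/4})$ if $k\in\{3,4\}$, and let $g=1$ otherwise. In both cases $d\ge g\rho\sqrt n/2$. Let $h$ be a power of two in $[g\sqrt n/(2L),\,g\sqrt n/L]$, and put
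$$\theta=\lceil d/(g\sqrt n)\rceil,\qquad \ell=\lceil L\sqrt n/g\rceil.$$

Peel, and discard isolated nodes, so that all degrees lie in $[d/12,d]$. Three applications of Corollary 6 give:

- a partition $E_1,\dots,E_g$ of the edges, such that each node has between $d/(25g)$ and $3d/g$ edges in each part;
- a partition $U_1,\dots,U_g$ of the nodes, such that each node has at most $3d/g$ neighbors in each part;
- a partition of the nodes into $h\ge g$ parts of size at most $7n/h$, such that each node has at least $d/(25h)$ neighbors in each part. We keep $g$ of these parts, $C_1,\dots,C_g$.

**Building Bundles.** For each $j\le g$ we perform a separate run, in which all nodes start *uncovered*. A node is *rich* while it has at least $\ell$ uncovered neighbors in $E_j$.

The centers $c\in C_j$ take turns. At the start of a turn, every node has an empty mailbox. We go through all neighbors $w$ of $c$, and do the following if $w$ is currently rich.

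1. Put $w$ into the mailboxes of $\ell$ of its uncovered $E_j$-neighbors.
2. If some mailbox now has $\theta$ entries, pick one such mailbox, say that of $v$. Declare $v$ *covered* with center $c_j(v)=c$. Its *bundle* consists of the $\theta$ walks $v,w',c$ with $w'$ in the mailbox. Withdraw these $\theta$ nodes $w'$ from all mailboxes.

A turn takes $O(d\ell)$ time, and keeping the lists of uncovered neighbors takes $O(|E_j|+n)$ time per run. The total is $O(g(n/h)d\ell+m)=\tilde O(m)$.

**Claim 10.** *Each run leaves $o(n)$ nodes uncovered.*

*Proof.* After each $w$ is processed, all mailboxes have fewer than $\theta$ entries, because $w$ itself is withdrawn whenever a mailbox fills. A node that was put in and not withdrawn lies in exactly $\ell$ mailboxes. So a turn ends with at most $3n\theta/\ell$ such nodes. The whole run makes at most $3n\theta$ withdrawals.

Let $W$ be the set of nodes that are rich at the end. They were rich throughout, so each was put into mailboxes in at least $d/(25h)$ turns. Therefore
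$$|W|\cdot\frac d{25h}\le3n\theta+\frac{7n}h\cdot\frac{3n\theta}\ell.$$
Since $\theta\le2d/(g\sqrt n)$, this gives $|W|\le1200n/L=o(n)$.

At most $|W|\cdot3d/g+3n\ell$ arcs of $E_j$ enter uncovered nodes, and each node is entered by at least $d/(25g)$. So at most $75|W|+75n\ell g/d$ nodes are uncovered. This is $o(n)$, because $\ell g/d\le2L/\rho=o(1)$. ∎

**Witnesses.** For each node $v$ covered in run $j$, distribute the at most $3d/g$ arcs $(v,u)$ with $u\in U_j$ evenly over its bundle from that run. Call the assigned walk $T(v,u)$. By Claim 10, only $g\cdot o(n)\cdot3d/g=o(m)$ arcs get no walk. We settle each edge $uv$ whose two arcs both have a walk, which is at least $m/3$ edges.

- If $k\in\{3,4\}$, the routines are $(u,v)\circ T(v,u)$ and $\bar T(v,u)$, of total length $5$. For $u\in U_j$, their jobs have the forms $(u,c,3)$ with $c\in C_j$, and $(c_j(v),v,2)$. There are $O(n^2/h+ng)=\tilde O(n^{5/4})$ such jobs.
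- If $k\ge5$, the routines are $T(u,v)$, then $\bar T(u,v)\circ(u,v)\circ T(v,u)$, then $\bar T(v,u)$, of total length $9$. There are $O(n+|C_1|^2)=\tilde O(n)$ jobs.

Each bundle walk is assigned to at most $\lceil3d/(g\theta)\rceil=O(\sqrt n)$ arcs. An arc is the first arc of at most one bundle walk, since the $E_j$ are disjoint and a node is covered at most once per run. It is the second arc of at most one, since the $C_j$ are disjoint and a node is withdrawn at most once per turn. So the load is $O(\sqrt n)$. This proves Lemma 4. ∎

## 5 Constant-stretch Spanner with Constant Update Time

We now prove Theorem 2. Assume $\epsilon\le1$ and let $D=\lceil52/\epsilon\rceil$. In this section, asymptotic notation treats $D$ as a constant, except in the stretch bound.

Let $\kappa$ be the least power of two with $\kappa^{D^2}\ge n$, and let $Q=\kappa^D=\Theta(n^{1/D})$. We name the vertices by $D$-digit strings in base $Q$. All dictionaries are lazily initialized arrays of size $\tilde O(n^2)$.

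The algorithm keeps a constant number of collections of walks. Whenever a collection has too many distinct endpoint pairs, it moves some of its walks on to a later collection.

### 5.1 Three Tools

The proofs are in Appendix B. The first tool splits any list with diverse labels among many colors, even though each label allows only a few colors, fixed in advance.

**Lemma 11 (Splitting).** *For each constant integer $s\ge1$, there are a constant $\gamma>0$ and palettes $\Gamma_s(v)\subseteq[Q^s]$ of size $\mathrm{polylog}(n)$, for $v\in V$, computable in $\tilde O(n)$ time, with the following property.*

*Let $A$ be a nonempty list of items labeled by vertices, where no vertex labels more than $|A|/Q^{s+4}$ items. In $O(|A|)$ time one can find disjoint sublists $A_i$, for at least $0.9Q^s$ colors $i$, such that $|A_i|\ge\gamma|A|/Q^s$ and every label in $A_i$ has $i$ in its palette.*

We use $s=1$ and $s=8$. Let $\gamma$ work for both, and let $\varphi=\mathrm{polylog}(n)$ bound the palette sizes.

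**Lemma 12 (Balancing).** *Suppose $M$ items are partitioned in two ways, with at most $M/P^5$ parts in total. In $O(M)$ time one can color the items with $P$ colors so that*
$$\sum_S\sum_{i=1}^P\big|\,x_{S,i}-|S|/P\,\big|=O(M/\sqrt P).$$
*Here $S$ ranges over the parts of both partitions, and $x_{S,i}$ counts the items of color $i$ in $S$.*

The third tool resembles the counting algorithm of Misra and Gries [MG82], but has worst-case bounds. A *pool* is an initially empty set of at most $n^{O(1)}$ items with keys, changed by external *events*. A *reducer* is given $B$ items with distinct keys and may read the data structure. In $O(B)$ time it proposes $\Omega(B)$ *moves* on disjoint items. Each move removes one or two of the given items from the pool and adds none.

**Lemma 13 (Pools).** *Let $B\ge n$. Suppose each event inserts or deletes $O(1)$ items and spoils $O(1)$ proposed moves, and that unspoiled moves remain executable. Then $O(1)$ time and $O(1)$ moves after each event suffice to keep the number of distinct keys at $O(BQ)$.*

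### 5.2 The Data Structure

**Cells.** The only level-$0$ *cell* is $V$. For a cell $U$ of level $l<D$ and a color $i\in[Q]$, let $U_i=\{v\in U:i\in\Gamma_1(v)\}$. If $|U_i|\le4\varphi|U|/Q$, then $U_i$ is a *child cell* of level $l+1$. At least $3/4$ of the colors give child cells.

A *node* is now a pair consisting of a cell and one of its vertices. Each level has at most $N=n\varphi^D=\tilde O(n)$ nodes. Level-$D$ cells have at most $(4\varphi)^D$ vertices. All cells are computed during preprocessing.

**Demands.** A level-$l$ *demand* is a walk in $G$ from a *tail* node to a *head* node of the same level-$l$ cell. It is either *open* or *forwarded*, and it is open when created. The level-$0$ demands are the edges of $G$, oriented arbitrarily. A forwarded demand has one successor at the next level, so each level has at most $n^2$ demands.

**Accounts.** Let $\Lambda=Q^7$. Number the demands with a given tail and head consecutively from $1$. For each node $x$ of level below $D$ and each $r\in\{0,\dots,2D\}$, there is an *account* $(x,r)$. Let $A_r(x)$ be the set of demands with tail $x$ and number at most $Q^r$. The account has a set of *members*
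$$M_r(x)\subseteq A_r(x),\qquad |M_r(x)|=\min\{|A_r(x)|,\ \Lambda Q^r\}.$$

When a demand is destroyed, the last demand with the same endpoints takes its number, and vacancies in $M_r(x)$ are refilled from $A_r(x)$. Thus creating or destroying a demand changes $O(1)$ memberships, and a member stays a member until it is destroyed.

**Probes.** A *probe* of account $(x,r)$ is a walk from its *owner* $x$ to a *tip* node in the same cell. It has a *stage* in $\{0,\dots,D\}$. Each member contributes two stage-$0$ probes, which are copies of its walk.

A probe has at most one successor, which lies in the same account at the next stage. A probe without a successor is *resting*. So the account has exactly $2|M_r(x)|$ resting probes, and at most that many probes of each stage.

We maintain two invariants, both of which hold automatically at stage $0$.

- **(I1)** The owner and tip of a stage-$j$ probe agree on their first $j$ digits.
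- **(I2)** Account $(x,r)$ has at most $2Q^r$ probes with any given stage and tip.

**Moves.** There are two kinds of moves.

- *Pairing.* Take resting probes $\pi,\pi'$ of stage $j<D$ with a common tip, whose owners are distinct and agree on digit $j+1$. Give them the successors $\pi\circ\bar\pi'$ and $\pi'\circ\bar\pi$. This preserves (I1), and we allow it only if it preserves (I2).
- *Forwarding.* Take an open demand $e\in M_r(x)$ in a cell $U$, and a resting probe $\pi$ of $(x,r)$ that no demand holds. Take a child cell of $U$ containing both the tip of $\pi$ and the head of $e$. Then $e$ becomes forwarded and *holds* $\pi$. Its successor is the demand $\bar\pi\circ e$ in that child cell.

**Destruction.** Deleting an edge destroys its level-$0$ demand. Destroying a demand or probe destroys everything built from it. A destroyed demand releases the probe it holds, and a probe that loses its successor rests again. If a held probe is destroyed or stops resting, its holder releases it and reopens, and the holder's successor is destroyed.

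Only $O(1)$ objects are built directly from any one object, and chains of such dependencies have length $O(D^2)$. So each update or move changes $O(1)$ objects and takes $O(1)$ time.

**Witnesses.** For an edge, follow its chain of demands until an open one is reached. Its witness has as routines the probes held along the chain, followed by that open demand.

A probe is at most $2^D$ times as long as the longest demand of its level. Hence level-$l$ demands have length at most $(2^D+1)^l$, and witnesses have length $2^{O(D^2)}$.

### 5.3 Bounding the Number of Jobs

Let $B=NQ^{50}$. For each level $l<D$ we have $D+1$ pools:

- for each stage $j<D$, the resting stage-$j$ probes, keyed by owner and tip;
- the open demands, keyed by tail and head.

**Lemma 14.** *Each pool of probes has a reducer that proposes pairing moves.*

*Proof.* Group the $B$ probes by their tip and by digit $j+1$ of their owner. There are at most $NQ$ groups. Discard those with fewer than $Q^{12}$ probes, which loses at most $B/2$ probes.

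Let $P=Q^8$. The owners within a group are distinct, so we can apply Lemma 11 with $s=8$ to each group, labeling probes by their owners. Trim the sublists of a group $A$ to the common size $\lceil\gamma|A|/P\rceil$. This leaves $M=\Omega(B)$ probes. Each has an *own color*, which lies in its owner's palette.

Partition these probes by sublist, and also by account. There are $O(NQ^9)\le M/P^5$ parts. So Lemma 12 gives each probe a second color, its *wish*, with total deviation $o(M)$.

Within each group and for all $i\ne i'$, match as many probes as possible that have own color $i$ and wish $i'$ with probes that have own color $i'$ and wish $i$. Consider a group with $t\ge0.9P$ sublists of size $z$. With no deviation, $t(t-1)z/P\ge0.8tz$ of its probes would be matched. Each unit of deviation loses at most two probes. So we obtain at least $0.4M-o(M)$ pairs.

Accept the pairs one at a time, rejecting those that would violate (I2). An account $(x,r)$ has at most $2\Lambda Q^r$ probes of stage $j+1$, including the accepted ones. So at most $\Lambda$ tips reach its limit in (I2).

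A rejected pair contains a probe whose partner is owned by such a tip. The wish of that probe then lies in the palette of that tip, and so in a set of at most $\Lambda\varphi$ colors determined by the probe's account. Thus at most $\Lambda\varphi M/P+o(M)=o(M)$ pairs are rejected. ∎

**Lemma 15.** *Each pool of open demands has a reducer that proposes forwarding moves using distinct probes.*

*Proof.* Let $d_x$ be the number of given demands with tail $x$. Their heads are distinct. Ignore the tails with $d_x<2\Lambda$, which loses at most $B/2$ demands.

For any other $x$, let $r$ be least such that $|A_r(x)|\le\Lambda Q^r$. It exists because $Q^{2D}\ge n^2$, and $r\ge1$ because $|A_0(x)|\ge d_x$. Then
$$M_r(x)=A_r(x)\qquad\text{and}\qquad |M_r(x)|\ge|A_{r-1}(x)|>\Lambda Q^{r-1}.$$
At most $\Lambda$ heads receive more than $Q^r$ demands from $x$. So the set $F$ of given demands that belong to $M_r(x)$ has size at least $d_x/2\ge\Lambda$.

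Only forwarded members hold probes of $(x,r)$. So at least $|M_r(x)|+|F|$ of its resting probes are not held. We store such probes in lists by tip, and draw $|F|$ of them by cycling through the nonempty lists.

By (I2), a list has at most $2(D+1)Q^r$ probes. So at least $\Lambda/(2(D+1)Q)$ lists stay nonempty throughout the drawing. Each tip is therefore drawn at most $1+2(D+1)Q|F|/\Lambda\le|F|/Q^5$ times.

Apply Lemma 11 with $s=1$ twice: to $F$ labeled by heads, and to the drawn probes labeled by tips. At least $0.55Q$ colors succeed in both applications and also give a child cell. For each such color, matching the two sublists gives at least $\gamma|F|/Q$ forwarding moves. The total is $\Omega(B)$. ∎

*Proof of Theorem 2.* Order the pools by level. Within a level, put the pools of probes first, by stage, and the pool of open demands last. A move affects only its own pool and later pools. The events of a pool are the updates of $G$ and the moves of earlier pools.

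Call a proposed move *spoiled* if an event changes one of its demands or probes after its reducer has started. Each event spoils $O(1)$ moves. Unspoiled moves remain legal. In particular, (I2) is safe: only the stage-$j$ pool creates stage-$(j+1)$ probes at its level, so events can only lower the counts its reducer relied on.

Lemma 13 therefore applies to every pool. It multiplies the number of events by a constant from one pool to the next, and there are $D(D+1)$ pools. So an update causes $O(1)$ work and changes $O(1)$ witnesses.

Each pool has $O(BQ)=\tilde O(n^{1+51/D})=O(n^{1+\epsilon})$ distinct keys. Only two kinds of routines lie in no pool:

- stage-$D$ probes, which have equal owner and tip by (I1);
- level-$D$ demands, which join nodes in cells of polylogarithmic size.

Both kinds have $\tilde O(n)$ endpoint pairs. Routines have $O(1)$ possible lengths, so there are $O(n^{1+\epsilon})$ jobs. Lemma 3 completes the proof. ∎

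## 6 Conclusion

We gave two deterministic dynamic spanners with worst-case guarantees. One has the optimal size-stretch trade-off up to logarithmic factors, and the other has optimal update time. Neither achieves both at once. Thus we do not settle the final goal stated in [BSS22]: stretch $2k-1$ and size $\tilde O(n^{1+1/k})$ in polylogarithmic time against an adaptive adversary.

Two intermediate questions remain. Can Theorem 1 be achieved with polylogarithmic recourse, rather than the $\tilde O(\sqrt n)$ of our algorithm? Can the stretch in Theorem 2 be made polynomial in $1/\epsilon$?

## References

- [AFI06] G. Ausiello, P. G. Franciosa, G. F. Italiano. Small stretch spanners on dynamic graphs. *JGAA*, 2006.
- [BBG+22] A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. *ICALP*, 2022.
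- [BFH19] A. Bernstein, S. Forster, M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. *SODA*, 2019.
- [BKS12] S. Baswana, S. Khurana, S. Sarkar. Fully dynamic randomized algorithms for graph spanners. *TALG*, 2012.
- [BKW03] A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. *JACM*, 2003.
- [BS07] S. Baswana, S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. *Random Structures & Algorithms*, 2007.
- [BSS22] S. Bhattacharya, T. Saranurak, P. Sukprasert. Simple dynamic spanners with near-optimal recourse against an adaptive adversary. *ESA*, 2022.
- [CKL+22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. *FOCS*, 2022.
- [CP25] J. Chuzhoy, M. Parter. Fully dynamic algorithms for graph spanners via low-diameter router decomposition. *SODA*, 2025. arXiv:2601.20718.
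- [FG19] S. Forster, G. Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. *STOC*, 2019.
- [GP17] O. Grossman, M. Parter. Improved deterministic distributed construction of spanners. *DISC*, 2017.
- [GUV09] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *JACM*, 2009.
- [KMZ24] R. Kyng, S. Meierhans, G. Zöcklein. A simple dynamic spanner via APSP. arXiv:2408.11368.
- [MG82] J. Misra, D. Gries. Finding repeated elements. *Science of Computer Programming*, 1982.
- [OvL81] M. Overmars, J. van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. *IPL*, 1981.
- [PRR97] C. G. Plaxton, R. Rajaraman, A. Richa. Accessing nearby copies of replicated objects in a distributed environment. *SPAA*, 1997.
- [Rag88] P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. *JCSS*, 1988.
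- [Wag02] D. Wagner. A generalized birthday problem. *CRYPTO*, 2002.

## A Missing Proofs from Section 4

*Proof of Lemma 5.* Scale each nonzero $w$ to have maximum $1$, and let $\mu_w=p\,w(X)$. Define
$$\Phi(Y)=\sum_w\Big(e^{\delta(w(Y)-(1+\delta)\mu_w)}+e^{-\delta(w(Y)-(1-\delta)\mu_w)}\Big).$$
Suppose each item joins $Y$ independently with probability $p$. Since $e^t\le1+t+t^2$ for $|t|\le1$, each exponential has expectation at most $1$. So $\mathbb E[\Phi]\le2n^3$.

Fix the items one at a time without increasing the conditional expectation. Each term is a product over items, so a decision involves only the functions whose support contains the item. With $O(\log n)$-bit floating-point arithmetic, all rounding errors together cost a factor of at most $2$. At the end every exponential is at most $4n^3$, and taking logarithms gives the claim. ∎

*Proof of Corollary 6.* Halve $X$ recursively for $\log h$ levels, using Lemma 5 with $p=1/2$. If a part has $x$ elements of $A$, each half has between $(1-\delta)x/2-L$ and $(1+\delta)x/2+L$. Iterating gives the bounds, since $\delta\log h\le1/100$. ∎

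## B Missing Proofs from Section 5

We use the following explicit extractor.

**Theorem 16 ([GUV09]).** *For all integers $a\ge t\ge1$ and all $\eta>0$, there is a polynomial-time computable function $\mathrm{Ext}$ that maps an $a$-bit string and a seed of $O(\log(a/\eta))$ bits to at least $t/2$ bits, with the following property. If $X$ takes no value with probability above $2^{-t}$, and $Y$ is an independent uniform seed, then $\mathrm{Ext}(X,Y)$ is within statistical distance $\eta$ of uniform.*

*Proof of Lemma 11.* Take $a=\log Q$, $t=2\log\kappa$, and $\eta=1/(20sD)$, and truncate the output. This gives $\mathrm{Ext}:[Q]\times[b]\to[\kappa]$ with $b=\mathrm{polylog}(n)$, which we tabulate. Let $\Gamma_0(v)$ be the set of values of $\mathrm{Ext}$ on all digits of $v$ and all seeds. Put
$$\Gamma_s(v)=\Gamma_0(v)^{sD}\subseteq[\kappa]^{sD}=[Q^s].$$

We first describe one step, on a nonempty list $A$ in which no vertex labels more than $|A|/(2Q^3)$ items. In particular, $|A|\ge2Q^3$.

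A digit value is *popular* in a position if more than $|A|/\kappa^3$ items have it there. Fewer than $\kappa^{3D}=Q^3$ vertices have only popular digits, and they label at most half of $A$. So for some position, the sublist $A'$ of items with an unpopular digit there has size at least $|A|/(2D)$. For a uniform item of $A'$, this digit takes no value with probability above $2D/\kappa^3\le\kappa^{-2}$.

Deal the items of $A'$ with each digit value cyclically among the $b$ seeds, and color each item by $\mathrm{Ext}(\text{digit},\text{seed})$. By Theorem 16, all but $2\eta\kappa$ colors have probability at least $1/(2\kappa)$ under the extractor. Each of these colors receives at least $|A'|/(2\kappa)-Qb\ge|A|/(5D\kappa)$ items. The step takes $O(|A|)$ time.

Now apply the step recursively to these sublists, to depth $sD$, and let $\gamma=(5D)^{-sD}$. Every list encountered has at least $\gamma|A|/Q^s$ items, where $A$ is the original list. The hypothesis of the step therefore holds throughout, because $Q\ge2/\gamma$. The fraction of colors that survive is at least $(1-2\eta)^{sD}\ge0.9$. ∎

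*Proof of Lemma 12.* Number the items of each part cyclically modulo $P^2$. The *type* of an item is its pair of numbers from the two partitions. There are $P^4$ types, and a part $S$ has $w_{S,\tau}\le|S|/P^2+1$ items of type $\tau$.

Color the types one at a time. Give $\tau$ the color $i$ that minimizes $\sum_Sw_{S,\tau}x_{S,i}/|S|$ for the current counts. The minimum is at most the average over colors. Summing the increases of $\sum_{S,i}x_{S,i}^2/|S|$ therefore gives
$$\sum_S\frac1{|S|}\sum_i\Big(x_{S,i}-\frac{|S|}P\Big)^2\le\sum_S\frac1{|S|}\sum_\tau w_{S,\tau}^2\le\frac{2M}{P^2}+\frac M{P^5}.$$
The Cauchy–Schwarz inequality, with $\sum_{S,i}|S|=2MP$, gives the claim.

The time is $O(M)$ plus $O(P^5)$ per part. Rounding each weight $1/|S|$ to a power of two makes the arithmetic integral after scaling, and loses only a constant factor. ∎

*Proof of Lemma 13.* For each key, keep counters $c_0,\dots,c_T$ that sum to its number of items, where $T=O(1)$ and $Q^T$ exceeds the size of the pool. An insertion increments $c_0$, and a deletion decrements any positive counter. Whenever $c_t\ge Q^{t+1}$, transfer its whole value to $c_{t+1}$. Let $N_t$ be the number of keys with $c_t>0$.

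A worker visits $t=0,\dots,T$ cyclically. If $N_t\ge B$, it picks $B$ such keys and one item of each, and runs the reducer. It then executes the unspoiled moves one at a time, decrementing $c_t$ whenever that counter is positive.

The selection and the reducer read the state as of the start of the visit. To allow this, we save the old value of each memory word the first time it is overwritten during the visit. This costs constant overhead.

Suppose the reducer proposes at least $\beta B$ moves, with $\beta\le1$. A cycle takes $O(B)$ steps. Give the worker a large enough constant number of steps per event that:

- each cycle sees at most $\beta B/4$ insertions;
- each run of the reducer for $t$ decrements counters $c_t$ at least $\beta B/2$ times.

This is possible because an event affects $O(1)$ keys and moves.

Let $\Psi_t$ be the sum of $c_0+\dots+c_t$ over all keys, with $\Psi_{-1}=0$. Consider
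$$W_t=\Psi_t+\Psi_{t-1}+Q^tN_t.$$
An insertion raises $W_t$ by at most $2$, and deletions do not raise it. Transfers do not raise it either: a transfer into $c_t$ raises $N_t$ by at most one and lowers $\Psi_{t-1}$ by at least $Q^t$.

If a visit to $t$ runs the reducer, then $W_t$ is no larger at the next visit to $t$. Otherwise $N_t<B$, so $W_t\le2\Psi_{t-1}+2BQ^{t+1}$ at that moment. Since $\Psi_{t-1}\le W_{t-1}$, where $W_{-1}=0$, we have at all times
$$W_t\le2\sup W_{t-1}+2BQ^{t+1}+B.$$
By induction, $W_t\le4BQ^{t+1}$. Hence $N_t\le4BQ$ for every $t$, and the pool has $O(BQ)$ distinct keys. ∎
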